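\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{ddd}[theorem]{Definition}
\numberwithin{equation}{section}
\newcounter{para}[section]
\renewcommand{\thepara}{\thesection.\arabic{para}}
\newcommand{\para}{\par\medskip\refstepcounter{para}\noindent\textit{\thepara.}\ }
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the failure of quantum unique ergodicity for negatively curved surfaces of finite area}
\author{Claude}
\date{Autonomous unpublished manuscript}

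\begin{document}
\maketitle

\begin{abstract}
We show that quantum unique ergodicity fails on certain smooth complete surfaces of finite area whose curvature is arbitrarily close to $-1$. These surfaces carry sequences of $L^2$-eigenfunctions which scar on any given closed geodesic, and sequences whose whole mass escapes. If the curvature is only required to be at most $-1/2$, then one smooth metric realizes as a microlocal lift every invariant measure which has mass at most one and two obvious symmetries.
\end{abstract}

\tableofcontents

\section{Introduction}

\para
A normalized eigenfunction of the Laplacian of a Riemannian manifold assigns an expectation value to each pseudodifferential operator of order zero. Along a sequence of eigenvalues tending to infinity these functionals accumulate at measures on the cosphere bundle, the microlocal lifts. The lifts are invariant under the geodesic flow. Bunke and Olbrich \cite{BO} set up this construction for hermitian vector bundles. They point to the problem of determining how large the set of lifts is when the flow is chaotic. We study this problem for the trivial line bundle over a surface of finite area.

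\para
Rudnick and Sarnak \cite{RS} conjectured that in negative curvature the Liouville measure is the only lift. This property is called quantum unique ergodicity (QUE). The conjecture was made for closed manifolds, and the same question has been studied for manifolds of finite volume, where one must also exclude a loss of mass at infinity. For Hecke eigenfunctions on the modular surface the answer is positive by the work of Lindenstrauss \cite{Li} and Soundararajan \cite{So}. Averaged equidistribution on manifolds with cusps is proved in \cite{Ze}, \cite{BZ}. For escape of mass in constant curvature see also the recent preprint \cite{CLT}.

Strong restrictions hold without arithmetic assumptions. On a closed negatively curved manifold every lift has positive entropy \cite{An}, and in dimension two it has full support \cite{DJ2}, \cite{DJN}. A recent survey is \cite{No}.

\para
QUE is known to fail for quantized cat maps \cite{FND}. It also fails for stadium billiards and for manifolds with flat parts \cite{Ha}. The latter examples, like the non-compact billiards of \cite{Ma}, rely on orbits which are not hyperbolic. In negative curvature, concentration on closed geodesics has been obtained for quasimodes of logarithmic width \cite{Br}, \cite{EN}, \cite{ES}. We know of no published example of true eigenfunctions violating QUE on a smooth complete manifold of finite volume whose curvature is bounded above by a negative constant.

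\para
We construct such examples. We start from a cusped hyperbolic surface with a reflection and change the metric conformally, far out in one cusp. Theorem \ref{A} says that {\em QUE fails for a smooth metric with curvature in $[-1-\varepsilon,-1+\varepsilon]$}. For this metric the zero measure is a lift, and so is a positive multiple of the symmetrized measure on any closed geodesic. Theorem \ref{B} says that for a suitable smooth metric of curvature at most $-1/2$ {\em the lifts of real odd eigenfunctions are exactly the symmetric invariant measures of mass at most one}. In particular, eigenfunctions can concentrate completely on a closed geodesic and its mirror image, in a region where the metric is still hyperbolic.

The derivatives of the curvature of our metrics are unbounded at infinity, and the method needs this. We do not decide the conjecture for smooth closed manifolds or for constant curvature.

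\para
The mechanism is as follows. On the fixed line of the reflection we prescribe a real function, a comb of narrow Gaussians. Poisson summation splits it into about $E$ converging Gaussian beams, where $E$ is large. Each beam can contract by a factor of about $E$ before it starts to spread. If all beams return to the fixed line perpendicularly and with real values before this happens, then the imaginary part of their sum yields a quasimode. A hyperbolic cusp just fails to offer enough such returns. We tip the balance by weakening the curvature slightly inside a thin tube around each beam. The contraction saved in this way lets the beams follow a prescribed closed geodesic before they enter the cusp.

Gaussian beams are classical \cite{Ra}. Gaussian combs are the grid states of \cite{GKP}, and the role of arithmetic progressions as near extremizers for the fractal uncertainty principle is known from \cite{DJ1}, \cite{Ka}. The idea of a wave which leaves a periodic orbit and refocuses on it after a logarithmic time goes back to \cite{FND}. Our passage from quasimodes to eigenfunctions uses a one-parameter family of operators, as does \cite{Ha}.

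\para
In Section \ref{lifts} we state the theorems and reduce them to the construction of a single eigenfunction (Proposition \ref{main}). Section \ref{geo} provides the geodesics and Section \ref{quasi} the quasimodes. Their mass is computed in Section \ref{mass}. In Section \ref{eig} we turn them into eigenfunctions.

\section{Microlocal lifts on surfaces with cusps}\label{lifts}

\para
Let $(M,g_0)$ be a connected, oriented, complete, non-compact hyperbolic surface of finite area. We assume that it has an orientation reversing isometric involution $\iota$ which maps each cusp to itself. An example is $\Gamma(2)\backslash\mathbb H^2$, the double of an ideal triangle. We call the fixed set of $\iota$ the {\em mirror}. Each cusp has coordinates $x\in\R/\Z$, $y\gg0$, with $g_0=y^{-2}(dx^2+dy^2)$ and $\iota(x,y)=(-x,y)$. We distinguish one cusp. Conditions on the {\em height} $y$ refer to this cusp.

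All metrics $g$ below are smooth, complete, $\iota$-invariant and conformal to $g_0$. We write $K$ for the curvature and $\Delta=\nabla^*\nabla$. A function $\psi$ is {\em odd} if $\iota^*\psi=-\psi$.

\para
Let $SM$ be the cosphere bundle. For $f\in C_c^\infty(SM)$ let $\Op(f)$ be a pseudodifferential operator of order zero with principal symbol $f$ and compactly supported kernel. Put $\sigma_\psi(f):=\langle\psi,\Op(f)\psi\rangle$.

\begin{ddd}
Let $V(g)$ be the set of limits of sequences $\sigma_{\psi_j}$, where the $\psi_j$ are real, odd, normalized $L^2$-eigenfunctions of $\Delta$ with eigenvalues tending to infinity. Let $\cI(g)$ be the set of positive measures on $SM$ of mass at most one which are invariant under the geodesic flow, under $\iota$, and under $\xi\mapsto-\xi$.
\end{ddd}

Measures are always tested against compactly supported functions. The usual arguments (see \cite{BO}, Section 2) are local. They show that $V(g)$ does not depend on $\Op$ and that $V(g)\subset\cI(g)$. By a diagonal argument $V(g)$ is closed. For a closed geodesic $\gamma$ let $\mu_\gamma\in\cI(g)$ be the average of the invariant probability measure on $\gamma$ over the two symmetries. Let $\chi(\gamma)>0$ be the Lyapunov exponent of $\gamma$.

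\para
We fix a compact set $M_0\subset M$.

\begin{theorem}\label{A}
Let $0<\varepsilon\le1/4$. There is a smooth complete metric $g$ of finite area, equal to $g_0$ on $M_0$ and satisfying $|K+1|\le\varepsilon$, with the following properties.
\begin{enumerate}
\item $0\in V(g)$.
\item For every probability measure $\mu\in\cI(g)$ there is $m\ge\varepsilon/100$ with $m\mu\in V(g)$.
\end{enumerate}
If only the first property is required, then we can arrange in addition that $K\to-1$ at infinity.
\end{theorem}

\begin{theorem}\label{B}
There is a smooth complete metric $g$ of finite area, equal to $g_0$ on $M_0$ and satisfying $K\le-1/2$, such that $V(g)=\cI(g)$.
\end{theorem}

\para
We call $g=\Omega g_0$ {\em admissible of type} $b\ge1$ if $\sup\Omega<2$, $K\le-1/2$, $\Omega=1$ outside the distinguished cusp, and
\[
g=\frac{dx^2+dy^2}{b^2y^2}\qquad\text{for large } y.
\]
Here we allow $y$ to be shifted by a constant.

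\begin{prop}\label{main}
Let $g$ be admissible of type $b$, let $\gamma$ be a closed geodesic of $g$, and let $0<\delta\le1/100$. There are smooth $\iota$-invariant functions $\rho_n$, converging uniformly to $1$, with the following properties.
\begin{enumerate}
\item The sets $\supp(\rho_n-1)$ are compact, lie in the distinguished cusp, and leave every compact set. On them the curvature of $\rho_ng$ satisfies $|K+b^2|\le30\,\delta b^2$.
\item The Laplacian of $\rho_ng$ on odd functions has a simple eigenvalue $\lambda_n$, with $\lambda_n\to\infty$.
\item The corresponding real normalized eigenfunctions satisfy $\sigma_{\psi_n}\to m\mu_\gamma$, where
\[
\Big(1+\frac{2\chi(\gamma)}{\delta b}\Big)^{-1}\le m\le1 .
\]
\end{enumerate}
\end{prop}

This is proved in Sections \ref{geo} to \ref{eig}. In the rest of this section we deduce the theorems from it.

\para\label{stab}
An odd function $v$ has mean zero on each closed horocycle in a cusp. For an admissible metric and large $Y$ this gives
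\begin{equation}\label{poinc}
\int_{y\ge Y}|v|^2\le(2\pi bY)^{-2}\int_{y\ge Y}|dv|^2 ,
\end{equation}
and similarly in the other cusps. So the odd part $\mathcal H$ of the Sobolev space $H^1$ embeds compactly into $L^2$, and the odd spectrum is discrete. Neumann bracketing and separation of variables in the cusps show that there are $O(\lambda)$ odd eigenvalues below $\lambda$.

Equip $\mathcal H$ with the conformally invariant norm $\|dv\|$. For $0<\Omega\le2$ the form $\int\Omega|v|^2\,d\mathrm{vol}_{g_0}$ defines a compact selfadjoint operator $T_\Omega$ on $\mathcal H$. Its eigenvectors are odd $L^2$-eigenfunctions for $\Omega g_0$, with reciprocal eigenvalues. If $\Omega$ and $\Omega'$ differ only above height $Y$, then $\|T_\Omega-T_{\Omega'}\|=O(Y^{-2})$ by (\ref{poinc}). Hence a simple odd eigenvalue and its eigenfunction change arbitrarily little under all changes of $\Omega\in(0,2]$ which take place high enough in the cusp.

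\para
Choose a sequence $f_i\in C_c^\infty(SM)$ which is dense in $C_0(SM)$. List the free homotopy classes of loops which are neither trivial nor homotopic into a cusp, so that each class occurs infinitely often. Fix sequences $\delta_j\le1/100$ and $1\le b_1\le b_2\le\dots$. Starting with $g_0$, we construct admissible metrics and heights $Y_j\to\infty$ inductively, where $Y_0$ lies above $M_0$. Step $j$ changes the metric only above $Y_{j-1}$.

We first raise the type to $b_j$. The metric $F(y)^{-2}(dx^2+dy^2)$ has curvature $FF''-F'^2$. So it suffices to let $F'$ increase to $b_j$ so slowly that $FF''\le1/2$. This only decreases $\Omega$.

Next we apply Proposition \ref{main} with $\delta_j$ to the closed geodesic $\gamma_j$ in the $j$th class. For large $n$ we obtain an admissible metric with a simple odd eigenvalue larger than $j$, whose eigenfunction satisfies
\[
|\sigma_\psi(f_i)-m_j\mu_{\gamma_j}(f_i)|<1/j\qquad(i\le j).
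\]
Here $m_j$ is the number given by the proposition.

Finally we choose $Y_j$ above $\gamma_j$ and $\supp(\rho_n-1)$, at distance at least one from the level $Y_{j-1}$. By \ref{stab} we can take it so large that such an eigenfunction survives all later changes.

The metrics stabilize on compact sets. Their limit $g$ is smooth and complete, and it has finite area since $g\le2g_0$. A closed geodesic $\gamma$ of $g$ equals $\gamma_j$ for infinitely many $j$. Therefore $m\mu_\gamma\in V(g)$, where $m$ is a limit point of the corresponding $m_j$.

\para
We use two facts about complete surfaces of finite area with $K\le-1/2$. First, the measures on closed geodesics are dense among the invariant probability measures (\cite{CS}, Sections 2 and 3). Secondly, there are closed geodesics $\gamma'_n$ with $\mu_{\gamma'_n}\to0$. Indeed, take the classes of $A_1^nA_2$, where $A_1\in\pi_1(M)$ is parabolic and $A_2$ moves its fixed point. These geodesics make one deep excursion into a cusp and spend a bounded time in each compact set. Since $V(g)$ is closed, we get $0\in V(g)$ for every choice of $\delta_j$ and $b_j$.

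For Theorem \ref{A} take $b_j=1$ and $\delta_j=\varepsilon/30$. Then $|K+1|\le\varepsilon$ and $\chi(\gamma)\le\sqrt{1+\varepsilon}$, so $m\ge\varepsilon/100$. The second property follows by density. For the last assertion let $\delta_j\to0$ instead.

For Theorem \ref{B} take $\delta_j=1/100$ and $b_j\to\infty$. Then $\mu_\gamma\in V(g)$ for all $\gamma$, so $V(g)$ contains all probability measures in $\cI(g)$. An arbitrary $\mu\in\cI(g)$ is the limit of the probability measures $\mu+(1-\mu(SM))\mu_{\gamma_n'}$. \qed

\section{A family of geodesics}\label{geo}

\para
From now on $g$, $\gamma$ and $\delta$ are as in Proposition \ref{main}. Our objects depend on an integer $n\to\infty$, which is mostly suppressed. The constants $c$, $C$, and those in $O$, $\lesssim$ and $\asymp$, do not depend on $n$ or on the indices $k,l$ introduced below.

We often compare Jacobi fields. Let $Y,Y_*$ be positive non-increasing solutions of $Y''=\kappa Y$ and $Y_*''=\kappa_*Y_*$ on an interval, where $1/2\le\kappa,\kappa_*\le C$. Assume that their logarithmic derivatives $\Gamma,\Gamma_*$ are bounded at the right end point. Both solutions decay at least exponentially, and
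\begin{equation}\label{wr}
\big(YY_*(\Gamma-\Gamma_*)\big)'=(\kappa-\kappa_*)YY_* .
\end{equation}
This gives $\|\Gamma-\Gamma_*\|_{L^1}\lesssim1+\|\kappa-\kappa_*\|_{L^1}$. If the right hand side is bounded, then $Y/Y_*$ is comparable to a constant. The same applies to increasing solutions, by reversing time.

\para\label{guide}
In the universal cover $\pi:\tilde M\to M$ we fix a lift $\mm$ of a non-compact component of the mirror. It is a geodesic with parabolic end points. We also fix a lift $\tilde\gamma$, a deck transformation $A$ which translates forward along it, and a point $\xi_0\in\partial\tilde M$ over the distinguished cusp. Let $\alpha$ be the unit speed geodesic which is perpendicular to $\mm$ at time $0$ and ends at $A^n\xi_0$.

As $n\to\infty$, the geodesic $\alpha$ converges to one which ends at $\tilde\gamma(+\infty)$, and $A^{-n}\alpha$ converges to the geodesic from $\tilde\gamma(-\infty)$ to $\xi_0$. We use the coordinates $(x,y)$, now with $x\in\R$, on the horoball at $A^n\xi_0$. Fix a large $y_0$, and let $T$ be the time at which $\alpha$ reaches height $y_0$ in this horoball. Then the following holds.
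\begin{enumerate}
\item The segment $\alpha([0,T])$ stays at bounded distance from $\tilde\gamma$. So its projection equidistributes on $\gamma$. The projection lies in a fixed compact set and avoids $\{y>y_0\}$.
\item After time $T$ the geodesic $\alpha$ is vertical. Its abscissa converges modulo $\Z$ to a point outside $\frac12\Z$, because $\tilde\gamma(-\infty)$ is not parabolic.
\end{enumerate}

Let $J$ be the normal Jacobi field along $\alpha$ with $J(0)=0$, $J'(0)=1$. We define
\[
N:=J(T)^{1/2},\qquad H:=N^{1/\delta},\qquad \Lambda:=\log H,
\]
\[
E:=HN^{-3},\qquad y_1:=H^{1/2}N^{-3},\qquad y_2:=H^{1/2}N^{1/4}.
\]
Then
\begin{equation}\label{T}
T=(2\delta+o(1))\Lambda/\chi(\gamma).
\end{equation}
On subintervals of $[0,T+2]$ the linearized flow along $\alpha$ is $O(N^2)$. By (\ref{wr}) this remains true along geodesics which stay $1/T$-close to $\alpha$. A continuity argument now gives, for $0\le t\le T$:
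\begin{equation}\label{gron}
\begin{gathered}
\text{the orbit of a vector at distance $\epsilon\le N^{-5}$ from $\dot\alpha(t)$}\\
\text{stays $O(N^2\epsilon)$-close to $\dot\alpha$ until time $T+2$.}
\end{gathered}
\end{equation}

\para\label{h}
By \ref{stab} the odd Dirichlet problem on $M\setminus\{y\ge y_1/2\}$ has $O(H^8)$ eigenvalues below $5H^8$. We choose $h$ with $H^4\le h^{-1}\le2H^4$ such that $h^{-2}$ has distance at least $c$ from its spectrum. A quantity is {\em negligible} if it is $O(h^\ell)$ for every $\ell$.

Let $-s$ be the logarithmic derivative at time $0$ of the decaying Jacobi field along $\alpha$. Then $s\asymp1$. We put $p:=\sqrt{\pi s}$. We orient $\mm$ so that positive Jacobi fields along $\alpha$ point towards increasing $x$ in the cusp.

\begin{lem}\label{fam}
There are a point $o\in\mm$ and geodesics $\alpha_k:[0,L_k]\to\tilde M$, indexed by the integers $|k|\le E\Lambda$, with the following properties.
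\begin{enumerate}
\item The geodesic $\alpha_k$ starts at $o$ at the angle $\theta_k=\sqrt h\,(pk+O(N^{-2}))$ to the normal of $\mm$. On $[0,T+2]$ its velocity is $O(1/H)$-close to that of $\alpha$.
\item Above height $y_0$ it ascends along a euclidean circle of radius $X_k=(1+o(1))H$. It ends at the top of this circle, whose abscissa is an integer. In particular $L_k-T=(1+o(1))\Lambda/b$.
\item Write this arc as $x=x_k(y)$. For $k>l$ and $y_0\le y\le3H/4$ we have $X_l-X_k\asymp(k-l)N^2$ and
\[
\frac{dx_k}{d(y^2)}\asymp\frac1H,\qquad
\frac{x_k-x_l}{y^2}\asymp\frac{d(x_k-x_l)}{d(y^2)}\asymp\frac{(k-l)N^2}{H^2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Consider the geodesic which starts on $\mm$ at signed distance $\tau$ from $\alpha(0)$ and at angle $\theta$ to the normal, where $|\tau|+|\theta|\le cN^{-5}$. Let $x_0$ be its abscissa at height $y_0$, and let $\phi$ be its angle with the vertical. The number $\nu:=y^{-1}\sin\phi$ is constant in the cusp. It is the reciprocal of the radius.

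By (\ref{wr}) and (\ref{gron}) the normal Jacobi fields $Y$ belonging to $\partial_\tau$ and $\partial_\theta$ satisfy $Y\asymp Y'\asymp N^2$ at height $y_0$. The corresponding variations of $x_0$ and $\nu$ are comparable to $Y$ and $Y'+bY$. So all four first derivatives of $(x_0,\nu)$ with respect to $(\tau,\theta)$ are positive and comparable to $N^2$.

We define $o$ by $\nu(\tau,0)=1/H$, so that $\tau\asymp H^{-1}N^{-2}$. For $|\theta|\lesssim\sqrt hE\Lambda$ we then have $\nu=H^{-1}(1+O(\Lambda/N))$. The abscissa of the top is $x_0+(\nu^{-2}-y_0^2)^{1/2}$, and its $\theta$-derivative has size $\asymp H^2N^2$. Hence it becomes an integer after a change of $\theta=\sqrt hpk$ by $O(H^{-2}N^{-2})$. The last assertion follows from $dx/dy=\nu y(1-\nu^2y^2)^{-1/2}$.
\end{proof}

\para
In the horoball the lifts of the curves $\pi\alpha_l$ and $\iota\pi\alpha_l$ are the curves $x=\pm x_l(y)+i$ with $i\in\Z$. We call them {\em direct} and {\em reflected strands}, according to the sign. Put $d:=N^2/H$.

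\begin{lem}\label{near}
For each strand other than $\alpha_k$ consider the time which $\alpha_k$ spends within euclidean distance $Cd$ of it at heights $y_2/2\le y\le3H/5$. The sum of these times is $O(N^{-1/3})$. The same holds at heights $y\ge H/2$ if we sum over the direct strands only.
\end{lem}

\begin{proof}
Consider a zone $Y\le y\le2Y$ in the first range. There $dt\asymp Y^{-2}d(y^2)$, and small distances between strands are comparable to horizontal distances. A function of $y^2$ whose derivative has size $\asymp\lambda$ passes near $O(1+\lambda Y^2)$ integers. So it is $O(d)$-close to $\Z$ during a time $O(d+d/(\lambda Y^2))$. We apply this to $x_k-x_l$ for $l\ne k$ and to $x_k+x_l$ for all $l$. The translates of $\alpha_k$ itself are too far away to contribute. The sum over $l$ is
\[
\lesssim dE\Lambda+\frac{dH^2\Lambda}{N^2y_2^2}\lesssim\Lambda N^{-1/2},
\]
and there are $O(\Lambda)$ zones.

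For $y\ge H/2$ let $x'$ be the abscissa measured from the centre of the circle of $\alpha_k$. Then $dt\asymp dx'/H$. A strand of index $l$ lies on a circle of radius $X_l$ with centre at $x'=i\in\Z$. We may assume $|i|\le3H$. Proximity to this circle implies $|X_k^2-X_l^2-2ix'+i^2|\lesssim dH$. For $i=0$ this forces $l=k$. For $i\ne0$ it holds during a time $O(d/|i|)$. The sum over $i$ and $l$ is $O(dE\Lambda^2)=O(\Lambda^2/N)$.
\end{proof}

Horizontal distances between strands are $O(1/H)$-Lipschitz functions of $y^2$ for $y\le3H/4$. By smoothing a characteristic function on the scale $cdH=cN^2$ in the variable $y^2$ we obtain smooth functions $0\le\omega_k(t)\le1$ along $\alpha_k$ with three properties:
\begin{enumerate}
\item On $\supp\omega_k$ we have $y_2\le y\le H/2$, and the horizontal distance to every other strand is at least $d$.
\item Above height $y_2$ we have $\omega_k=1$ outside a set of times of bounded measure.
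\item $|\partial_t^j\omega_k|\le C_j(y^2/N^2)^j$ for all $j$.
\end{enumerate}
The second property follows from Lemma \ref{near}.

\section{Construction of quasimodes}\label{quasi}

\para
We begin with the comb. Put $q:=2\pi/p$, so that $sq^2=4\pi$. Define
\[
e_k(z):=\exp\Big(-\frac{z^2}{2E^2}-\frac{(pk-sz)^2}{2(E^2+is)}-\frac{isz^2}2+ipkz\Big),
\qquad A_0:=\frac1q\sqrt{\frac{2\pi}{E^2+is}} .
\]

\begin{lem}\label{comb}
For $z\in\R$ we have
\[
A_0\sum_{k\in\Z}e_k(z)=e^{-z^2/2E^2}\sum_{j\in\Z}e^{-E^2(z-jq)^2/2}.
\]
In particular, the left hand side is real.
\end{lem}

\begin{proof}
For $v=z-jq$ we have $z^2=2zv-v^2+j^2q^2$. Since $sq^2=4\pi$, this gives $e^{isz^2/2}=e^{iszv-isv^2/2}$. So the sum over $j$ equals $e^{-isz^2/2}\sum_jG_z(z-jq)$, where $G_z(v):=e^{-(E^2+is)v^2/2+iszv}$. Now apply Poisson summation to $G_z$.
\end{proof}

\para
Define $a<1$ by $(H/y_2)^{1-a}=N^6$. Then $1-a=24\delta/(2-\delta)$, and
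\[
\varkappa:=(1-a^2)b^2\le25\,\delta b^2 .
\]
We fix $k$ and mostly drop it from the notation. Let $R$ be the solution of
\[
R''=\big(-K(\alpha_k(t))-\varkappa\,\omega(t)\big)R,\qquad R(0)=E,\quad R'(L)=0 .
\]
It is positive and decreasing. Put $\Gamma:=R'/R$ and $w:=\sqrt h\,R$. The number $w(t)$ will be the width of the beam.

The constancy of the Wronskian of $R$ and the Jacobi field vanishing at $o$ gives $R(T)\asymp E/N^2$. In the cusp we have $y\asymp e^{b(t-T)}$. We use (\ref{wr}) to compare $R$ with $e^{-bt}$ below $y_2$ and with $e^{-abt}$ above $y_2$. This yields
\begin{equation}\label{R}
R\asymp\frac{H}{N^5y}\,\max\{1,(y/y_2)^{1-a}\}\qquad(y\ge y_0).
\end{equation}
In particular $R\gtrsim N$ and $w\lesssim H^{-1}N^{-3}$ everywhere. In the cusp $yw\lesssim N/H$, and therefore
\begin{equation}\label{om}
|\partial_t^j\omega|\le C_j(Nw)^{-j}.
\end{equation}
Next we compare $R$ with the decaying Jacobi field along $\alpha$. We integrate (\ref{wr}) from time $0$ up to height $y_2$. On this interval the coefficients differ by $O(1/H)$, and we get
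\begin{equation}\label{G0}
E^2|\Gamma(0)+s|\lesssim\big(HN^{-5}/y_2\big)^2+E^2/H\lesssim HN^{-6}.
\end{equation}

\para
Let $(t,r)$ be Fermi coordinates along $\alpha_k$, and put $\zeta:=r/w(t)$. The {\em tube} around $\alpha_k$ is the set $\{-1\le t\le L,\ |\zeta|\le5\Lambda\}$. By translation and reflection we get tubes around all strands. We fix a function $\eta(t)\ge0$ with $\int\eta=1$ and bounded derivatives, supported where $y_1\le y\le2y_1$.

\begin{lem}\label{disj}
At heights $y_1/100\le y\le100y_2$ the direct tubes are pairwise disjoint. The part of a tube which lies over $\supp\eta\cup\supp\omega$ meets no other tube, direct or reflected.
\end{lem}

\begin{proof}
At the given heights the euclidean radius of a tube is $O(\Lambda H^{-1}N^{-5})$ by (\ref{R}). On the other hand, Lemma \ref{fam} gives $H^{-1}N^{-4}\lesssim|x_k-x_l|\lesssim\Lambda N^{-1/2}$ for $k\ne l$. This proves the first assertion. For $y\le3y_1$ all $x_k(y)$ are $o(1)$-close to the abscissa of $\alpha$. So by \ref{guide} the reflected tubes are far away from the direct ones. Over $\supp\omega$ the radii are $O(\Lambda N/H)=o(d)$.
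\end{proof}

\para
Let $B(t)>0$. For a function on the tube we write $f=\cO(B)$ if, for each $j$, its derivatives of order $j$ in $(t,r)$ are bounded by $C_j\Lambda^{C_j}Bw^{-j}$. For example, $r=\cO(w)$, and $\Gamma,\Gamma'=\cO(1)$ by (\ref{om}). The metric is $dr^2+G^2dt^2$, where $G=1-\frac12K(\alpha_k(t))r^2+\cO(w^3)$.

Put $S_0:=t+\frac12\Gamma r^2$ and $Z:=\partial_t+\Gamma r\partial_r$. Thus $Z$ is the $t$-derivative at constant $\zeta$. We compute
\[
|dS_0|^2=1-\varkappa\omega r^2+\cO(w^3),\quad
\nabla S_0=Z+\cO(w^2)\partial_t,\quad
\Delta S_0=-\Gamma+\cO(w).
\]
We look for a complex phase $S=S_0+h\Psi$ and a real function $W(\zeta)$ such that
\begin{equation}\label{helm}
h^2\Delta e^{iS/h}=\big(1-\varkappa\omega r^2+2h\eta W\big)e^{iS/h}.
\end{equation}
This equation is equivalent to
\begin{equation}\label{tr}
Z\Psi=\eta W+\tfrac i2\Gamma+\cN(\Psi),
\end{equation}
where
\[
\cN(\Psi)=f_1+if_2+f_3\,\partial_t\Psi-\tfrac h2\big(\langle d\Psi,d\Psi\rangle+i\Delta\Psi\big).
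\]
Here the bracket is complex bilinear, and $f_1=\cO(wR^2)$, $f_2=\cO(w)$, $f_3=\cO(w^2)$ are real.

Let $\sqrt h\,z$ be the arc length on $\mm$, measured from $o$. We require $e^{iS/h}=e_k(z)$ on $\mm$. This prescribes the initial value $\Psi^0(\zeta)$ of $\Psi$. Inside the tube we have $r=\sqrt hz+\cO(w^3)$ and $t=\theta_k\sqrt hz+\cO(w^3)$ on $\mm$. Hence
\[
\Re\Psi^0=(pk-\theta_k/\sqrt h)z-\tfrac12(s+\Gamma(0))z^2+\cO(\sqrt hE^3+1).
\]
By Lemma \ref{fam} and (\ref{G0}) we obtain
\begin{equation}\label{init}
\Re\Psi^0=\cO(HN^{-5}),\qquad \Im\Psi^0=\cO(1),\qquad \Im\Psi^0\ge c(\zeta^2+k^2/E^2).
\end{equation}

From now on $B(t):=\min\{R(t)^2/N,\,HN^{-5}\}$. This function is non-increasing, and $B\gtrsim N$. On $\supp\eta$ we have $R^2\asymp HN^{-4}$. So $B\asymp HN^{-5}$ up to the end of $\supp\eta$.

\begin{lem}\label{beam}
There are $\Psi$ with initial value $\Psi^0$ and a real function $W=\cO(HN^{-5})$ which solve (\ref{tr}) up to a negligible error, such that $A_0e^{iS/h}$ is real for $t=L$ and
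\[
\Re\Psi=\cO(B),\qquad \Im\Psi=\Im\Psi^0(\zeta)+\tfrac12\log(R/E)+\cO(1/N).
\]
\end{lem}

\begin{proof}
Choose $\vartheta\in[0,2\pi)$ congruent to $L/h+\arg A_0$. Since $\Gamma(L)=0$, the reality condition holds if $\Re\Psi=-\vartheta$ for $t=L$. We use the coordinates $(t,\zeta)$ and write $\mm$ as $t=t_0(\zeta)$. Given $\Psi$, we define
\begin{align*}
I(t,\zeta)&:=\Psi^0(\zeta)+\int_{t_0(\zeta)}^t\big(\tfrac i2\Gamma+\cN(\Psi)\big)\,dt',\\
W(\zeta)&:=-\vartheta-\Re I(L,\zeta),\qquad
\mathcal T\Psi:=I+W\int_0^t\eta .
\end{align*}
Then $\mathcal T\Psi$ satisfies the conditions at both ends.

Assume that $\Re\Psi=\cO(B)$ and $\Im\Psi=\cO(1)$. We have $h/w^2=R^{-2}$, $B/R^2\le1/N$ and $wR^2\lesssim B/N$. Therefore
\[
\Re\cN(\Psi)=\cO(B/N),\qquad \Im\cN(\Psi)=\cO(1/N).
\]
Since $L=O(\Lambda)$, it follows from (\ref{init}) that $W$ and $\Re\mathcal T\Psi$ are $\cO(HN^{-5})$, and that $\Im\mathcal T\Psi$ has the asserted form. Beyond $\supp\eta$ we have
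\[
\Re\mathcal T\Psi=-\vartheta-\int_t^L\Re\cN(\Psi)\,dt'=\cO(B).
\]
So $\mathcal T\Psi$ satisfies the assumptions again.

If two such functions differ by $\cO(\epsilon)$, with $\epsilon$ independent of $t$, then their images under $\cN$, and hence under $\mathcal T$, differ by $\cO(\epsilon/N)$. The iterates $\Psi_j:=\mathcal T^j0$ therefore satisfy $\Psi_{j+1}-\Psi_j=\cO(HN^{-j})$, and $\Psi_j$ solves (\ref{tr}) up to $\cO(HN^{-j})$. We take $\Psi:=\Psi_j$, where $j$ tends to infinity sufficiently slowly with $n$.
\end{proof}

Note that $dS=dt+\cO(w)$.

\para\label{pot}
Let $0\le\beta\le1$ be an even smooth function which equals $1$ on $[-\frac12,\frac12]$ and is supported in $[-1,1]$. We define the {\em beam}
\[
u_k:=c_0A_0\,\beta(\zeta/\Lambda)\,e^{iS/h}.
\]
The common constant $c_0>0$ is chosen such that the numbers $m_k:=\int|u_k(0,r)|^2dr$ have sum one. It is bounded above and below by powers of $h$. By (\ref{init}) and Lemma \ref{beam}, $u_k$ and its derivatives are negligible where $|\zeta|\ge\Lambda/3$. Moreover,
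\begin{equation}\label{mk}
\int|u_k(t,r)|^2dr=(1+o(1))\,m_k
\end{equation}
uniformly in $t$ and $k$.

Choose an even function $F\in C_c^\infty((-5,5))$ with $F(v)=v^2$ for $|v|\le1$ and $|F''|\le2$. On the $k$th tube consider the function
\[
-\varkappa\,\omega\,\Lambda^2w^2F(\zeta/\Lambda)+2h\,\eta\,W(\zeta)\,\beta(\zeta/2\Lambda).
\]
We project these functions to $M$ and let $\rho-1$ be the sum of all of them and of their mirror images. By Lemma \ref{disj} the summands have disjoint supports, and on $\supp u_k$ the function $\pi^*\rho$ equals the factor in (\ref{helm}). So $(h^2\Delta-\pi^*\rho)u_k$ is negligible.

The function $\rho-1$ and its gradient tend to zero uniformly. The second derivatives of the term containing $W$ are $\cO(HN^{-5}R^{-2})=\cO(1/N)$. By (\ref{om}) the second derivatives of the other term which involve $\partial_t$ are $O(\Lambda/N)$. The curvature of $\rho g$ is $\rho^{-1}(K+\frac12\Delta\log\rho)$. On $\supp(\rho-1)$ it therefore equals
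\begin{equation}\label{curv}
-b^2+\tfrac12\varkappa\,\omega F''(\zeta/\Lambda)+o(1).
\end{equation}
For large $n$ this differs from $-b^2$ by at most $26\,\delta b^2$.

\para
We restrict $u_k$ to the part of its tube between $\mm$ and the line $t=L_k$, and extend it by zero. By Lemma \ref{fam} this line lies on a lift of the mirror, and $\Im u_k$ vanishes on it. Put $U:=\sum_ku_k$. By Lemma \ref{comb} and (\ref{init}), the boundary value of $\Im U$ on $\mm$ is negligible with all its derivatives. After subtracting a negligible function supported near $o$ from $\Im U$, we obtain a continuous, piecewise smooth function $U'$ with compact support. Let $\pi_*$ denote summation over the fibres of $\pi$. We define
\[
u:=\pi_*U'-\iota^*\pi_*U',\qquad P:=h^2\Delta-\rho .
\]

\begin{prop}\label{qm}
The function $u$ is real, odd, compactly supported and of Sobolev class $H^2$. The norm $\|Pu\|$ is negligible.
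\end{prop}

\begin{proof}
The distribution $P\pi_*U'$ is the sum of a negligible function and a measure carried by the mirror. This measure is $\iota$-invariant, so it cancels in $Pu$. Elliptic regularity gives $u\in H^2$.
\end{proof}

\section{The mass of the quasimodes}\label{mass}

\para
The aim of this section is the following statement.

\begin{prop}\label{meas}
For $f\in C_c^\infty(SM)$ we have $\langle u,\Op(f)u\rangle=T\mu_\gamma(f)+o(\Lambda)$. Furthermore,
\[
T-o(\Lambda)\le\|u\|^2\le T+4\Lambda/b+o(\Lambda).
\]
\end{prop}

By (\ref{T}) it follows that, along a subsequence, $\sigma_{u/\|u\|}\to m\mu_\gamma$ with $m$ as in Proposition \ref{main}.

\para
In this section $t$ is the Fermi coordinate along $\alpha$. Let $\Sigma_t$ be its level curves, with unit normal $\mathbf n$. Let $t_1$ be the time at which $\alpha$ has height $y_1/2$. We claim that
\begin{equation}\label{flux}
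\int_{\Sigma_t}|U|^2=1+o(1)\qquad\text{uniformly for }0<t\le t_1 .
\end{equation}
In this range the geodesics $\alpha_k$ are $O(H^{-1/2})$-close to $\alpha$ in position and direction. So the phase of each beam satisfies $\partial_{\mathbf n}S=1+O(1/H)$. By (\ref{mk}) and the Cauchy--Schwarz inequality we have $\int_{\Sigma_t}(\sum_k|u_k|)^2\lesssim E\Lambda=o(H)$. Therefore
\[
\Im\int_{\Sigma_t}\bar U\,h\partial_{\mathbf n}U=\int_{\Sigma_t}|U|^2+o(1).
\]
By Green's formula the left hand side is independent of $t$ up to a negligible error. At $t_1$ the beams are disjoint by Lemma \ref{disj}. So (\ref{flux}) follows from (\ref{mk}).

\para
We split $U$ into three parts. The first is $U_1=\beta_T(t)U$, where $\beta_T$ is supported in $[1,T-1]$, equals $1$ on $[2,T-2]$, and has bounded derivatives. The second part $U_2$ consists of the pieces of the beams beyond $\Sigma_{T+1}$. By (\ref{flux}) the remaining part contributes $O(1)$ to $u$ in $L^2$. The contributions of $U_1$ and $U_2$ to $u$ have disjoint supports.

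Below height $y_2$ the support of $U_2$ projects injectively to $M$. There we compute its norm by (\ref{flux}) up to $t_1$, and by (\ref{mk}) and Lemma \ref{disj} afterwards. Above $y_2$ suppose that the $k$th tube meets a translate of the $l$th, during times of length $\tau$ along the first and $\tau'$ along the second. The resulting cross term is $O(m_k\tau+m_l\tau')$. By Lemma \ref{near} the sum of all these terms is $O(N^{-1/3})$. Hence
\[
\|\pi_*U_2\|^2=(1+o(1))\Lambda/b .
\]
So the contribution of $U_2$ to $u$ has squared norm at most $(4+o(1))\Lambda/b$. On any fixed compact set its norm is $O(1)$.

\para
It remains to consider $U_1$. Let $\mathcal G$ be the group of all lifts of $\mathrm{id}$ and $\iota$ to $\tilde M$. Over a small disc in $M$ the contribution of $U_1$ to $u$ is a sum of $O(\Lambda)$ functions $v_j$. They have the form $\pm\frac1{2i}G^*U_1$ or $\pm\frac1{2i}G^*\bar U_1$ with $G\in\mathcal G$. Put $\xi_j:=G^*dt$ in the first case and $\xi_j:=-G^*dt$ in the second. On $\supp U_1$ every beam satisfies $dS=dt+O(1/H)$. Thus on the disc we have $\|v_j\|=O(1)$ and
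\begin{equation}\label{loc}
\|(-ihd-\xi_j)v_j\|\lesssim H^{-1}(E\Lambda)^{1/2}\le H^{-1/2}.
\end{equation}
The symbol calculus gives $\Op(f)v_j=f(\xi_j)v_j+O(H^{-1/2})$ locally in $L^2$.

We claim that $|\xi_i-\xi_j|\ge cN^{-5}$ on $\supp v_i\cap\supp v_j$ if $i\ne j$. The reflection in $\mm$ maps $\dot\alpha(-t)$ to $-\dot\alpha(t)$. So it suffices to show the following: if $t\in[0,T]$, $t'\in[-T,T]$, and $G\dot\alpha(t')$ is $N^{-5}$-close to $\dot\alpha(t)$, then $G=1$ and $t'-t=o(1)$.

By (\ref{gron}) the vector $G\dot\alpha(T+1+t'-t)$ is $o(1)$-close to $\dot\alpha(T+1)$. In particular, its projection lies above height $y_0$ and points upwards. The projection of $\alpha$ has this property only after time $T$. Comparing heights we get $t'-t=o(1)$. Hence $G$ moves $\alpha(T+1)$ by $o(1)$. By \ref{guide} this point projects into a compact set disjoint from the mirror. So $G=1$, and the claim follows.

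We now integrate by parts along a vector field $X$ of size $O(N^5)$, with derivatives $O(N^{10})$, such that $(\xi_i-\xi_j)(X)=1$ on the common support. By (\ref{loc}) we get $\langle v_i,\phi v_j\rangle=O(N^5H^{-1/2})$ for $i\neq j$ and for functions $\phi$ with compact support in the disc and bounded derivatives. So the cross terms sum to $o(1)$. By (\ref{flux}), and since $\alpha$ equidistributes on $\gamma$, the diagonal terms sum to $T\mu_\gamma(f)+o(\Lambda)$. The same computation with $f=1$ gives the squared norm $T+o(\Lambda)$. This proves Proposition \ref{meas}. \qed

\section{From quasimodes to eigenfunctions}\label{eig}

\para
We now normalize $u$ so that $\|u\|=1$. A quasimode need not be close to an eigenfunction, since other eigenvalues may lie nearby. We remove these by a tiny perturbation which almost annihilates $u$. It takes place near the zone $\cZ:=\{y_1/8\le y\le y_2\}$. There $u$ is smooth, and each of its derivatives is bounded by a power of $1/h$. Put $\cZ_0:=\{y_1/4\le y\le y_1/2\}$.

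\begin{lem}\label{obs}
For real odd $v$ in the domain of $P$ we have
\[
\|v\|\lesssim h^{-2}\big(\|Pv\|+\|v\|_{L^2(\cZ_0)}\big).
\]
\end{lem}

\begin{proof}
We cut $v$ into a lower and an upper part by a function of $y$ which varies only in the interior of $\cZ_0$. By the local energy estimate the commutator terms are $O(\|Pv\|+\|v\|_{L^2(\cZ_0)})$. So it suffices to prove $\|v\|\lesssim h^{-2}\|Pv\|$ for each part. On the support of the lower part $\rho=1$, and the estimate follows from the choice of $h$ in \ref{h}.

For the upper part we may assume by approximation that $v$ is smooth with compact support. We multiply $Pv$ by $\partial_yv$ and integrate. The Laplacian contributes zero, and we obtain
\[
\langle Pv,\partial_yv\rangle=\frac1{2b^2}\int\partial_y(\rho y^{-2})\,v^2\,dx\,dy\le-\frac12\int y^{-1}v^2\,d\mathrm{vol}_g .
\]
Here we used that $\rho-1$ and $y\partial_y\rho$ are $o(1)$. Together with (\ref{poinc}) for $Y=1/h$ this gives
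\[
\|v\|^2\le2h^{-1}\|Pv\|\|dv\|+(h/2\pi)^2\|dv\|^2 .
\]
We may assume $\|Pv\|\le\|v\|$. Then $h^2\|dv\|^2\le3\|v\|^2$, and the estimate follows.
\end{proof}

\para
The next lemma uses the fact that the beams cross their mirror images.

\begin{lem}\label{rig}
Let $\varphi$ be a real smooth function on $\{y_1/10\le y\le3y_2/2\}$, each of whose derivatives is bounded by a power of $1/h$. Assume that $u\,d\varphi-\varphi\,du$ is negligible with all its derivatives. Then for each fixed $\ell$ there is a constant $c_\varphi$ such that $\varphi-c_\varphi u$ is negligible on $\cZ\cap\{|u|\ge h^\ell\}$.
\end{lem}

\begin{proof}
A {\em ray} is the part in $\cZ$ of a curve $\zeta=\mathrm{const}$ of a direct or reflected beam, along which this beam has modulus at least $h^{\ell+1}$. Let $\mathcal R$ be the union of all rays. By Lemma \ref{disj} each point of $\cZ$ lies in at most one direct and one reflected tube. By Lemma \ref{beam} the modulus of a beam varies by a factor at most $H$ along a curve $\zeta=\mathrm{const}$. Hence $\mathcal R$ contains $\cZ\cap\{|u|\ge h^\ell\}$.

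Inside $\cZ$ a direct ray winds $\asymp y_2^2/H=N^{1/2}$ times around the cusp, and a reflected ray does so in the opposite sense. So every direct ray meets every reflected ray. Since $\mathcal R$ is $\iota$-invariant, any two of its points are joined in $\mathcal R$ by a path of length $O(\Lambda)$.

We next show that on $\mathcal R$
\begin{equation}\label{jet}
\max_{0\le j\le3}|(hX)^ju|\ge h^{\ell+2},\qquad X:=by(\partial_x+\partial_y).
\end{equation}
Near a point of $\mathcal R$ the function $u$ is a sum of two or four exponentials, up to a negligible error. They come from a direct beam, a reflected beam, and their conjugates. The $X$-derivatives of their phases are $\pm(\cos\phi+\sin\phi)$ and $\pm(\cos\phi'-\sin\phi')$ up to $O(1/H)$. Here $\phi,\phi'\asymp y/H$ are the angles with the vertical. These numbers are at least $H^{-3/5}$ apart, so their Vandermonde matrix has an inverse of norm $O(H^{6/5})$. For $j\le3$ we have $(-ihX)^je^{iS/h}=((XS)^j+O(H^{-3}))e^{iS/h}$. This proves (\ref{jet}).

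Let $u_I,\varphi_I$ denote partial derivatives with respect to $(x,y)$. On a set where $|u|$ exceeds a fixed power of $h$, all derivatives of $\varphi/u$ of positive order are negligible. So the minors $u_I\varphi_{I'}-u_{I'}\varphi_I$ are negligible there. By (\ref{jet}) and Taylor's formula, for every large $j$ each point of $\mathcal R$ is $h^j$-close to a point where $|u|\ge h^{4j}$. Hence the minors are negligible on $\mathcal R$. Put
\[
c_*:=\sum_{|I|\le3}u_I\varphi_I\Big/\sum_{|I|\le3}u_I^2 .
\]
By (\ref{jet}) the denominator is bounded below on $\mathcal R$ by a power of $h$. So $\varphi_I-c_*u_I$ is negligible on $\mathcal R$ for $|I|\le4$. Differentiating the quotient we see that $dc_*$ is negligible on $\mathcal R$, too. Thus $c_*$ is constant on $\mathcal R$ up to a negligible error.
\end{proof}

\para
Fix a large number $\ell$. In what follows the exponents $C$ do not depend on $\ell$. Choose a negligible $\epsilon>0$ with $\|Pu\|\le\epsilon^2$. Let $\beta_1(y)\ge0$ be a cut-off function which equals $1$ for $y_1/16\le y\le2y_2$ and is supported in $y_1/32\le y\le4y_2$. Let $Q\ge0$ be the differential operator with quadratic form
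\[
\langle v,Qv\rangle=\int\beta_1\Big(|u\,dv-v\,du|^2+\epsilon\,\beta(u/2h^\ell)\,|v|^2\Big).
\]
It commutes with $\iota$. Its first part annihilates $u$, so $\|Qu\|\lesssim\epsilon h^\ell$.

On odd functions consider the analytic family $P_\tau:=P+\tau Q$, $0\le\tau\le h^\ell$. These operators have compact resolvent. Put $\epsilon_0:=\epsilon h^{2\ell-1}$. Since $\|P_\tau u\|<\epsilon_0$, each $P_\tau$ has an eigenvalue in $[-\epsilon_0,\epsilon_0]$. Let $\Pi_\tau$ be the spectral projection for this interval.

The eigenvalue branches are non-decreasing, and $\operatorname{Tr}(\Pi_\tau Q\Pi_\tau)$ is the sum of the derivatives of those which lie in the interval. By \ref{stab} only $O(h^{-2})$ branches ever meet it. Therefore
\[
\int_0^{h^\ell}\operatorname{Tr}(\Pi_\tau Q\Pi_\tau)\,d\tau\lesssim h^{-2}\epsilon_0 .
\]
We fix a value of $\tau$ for which the trace is $O(\epsilon h^{\ell-3})$.

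Let $\varphi$ be a real normalized eigenfunction of $P_\tau$ with eigenvalue $e\in[-\epsilon_0,\epsilon_0]$. Then $\langle\varphi,Q\varphi\rangle\lesssim\epsilon h^{\ell-3}$. By elliptic regularity each derivative of $\varphi$ is bounded on $\supp\beta_1$ by a power of $1/h$ independent of $\ell$. The form $u\,d\varphi-\varphi\,du$ is negligible in $L^2$ where $\beta_1=1$. By interpolation $\varphi$ satisfies the assumptions of Lemma \ref{rig}. We have $|c_\varphi|\le h^{-C}$, because $|u|\ge h^C$ at some point of $\cZ_0$.

The second part of the quadratic form shows that the integral of $\varphi^2$ over $\cZ\cap\{|u|\le h^\ell\}$ is $O(h^{\ell-3})$. Altogether we obtain
\[
\|\varphi-c_\varphi u\|_{L^2(\cZ_0)}\le h^{\ell/2-C},\qquad \|P(\varphi-c_\varphi u)\|\le h^{\ell-C}.
\]
If $\ell$ is large enough, then Lemma \ref{obs} shows that $\varphi$ is $O(h)$-close to $\pm u$ in $L^2(M)$. Two orthonormal functions cannot both have this property. So $e$ is a simple eigenvalue.

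\para
It remains to absorb $\tau Q$ into the metric. Put $D:=(1+\tau h^{-2}\beta_1u^2)^{1/2}$. After an integration by parts the quadratic form of $P_\tau-e$ reads
\[
\int h^2D^2|dv|^2-(\rho+e+\rho')|v|^2 .
\]
Here $D-1$ and $\rho'$ are smooth, $\iota$-invariant, supported in $\supp\beta_1$, and $O(h^{\ell-C})$ in $C^4$. We define
\[
\rho_n:=\frac1{1+e}\Big(\frac{\rho+e+\rho'}{D^2}+\frac{h^2\Delta D}{D}\Big),\qquad \lambda_n:=\frac{1+e}{h^2}.
\]
Then $(P_\tau-e)v=0$ is equivalent to $\Delta(Dv)=\lambda_n\rho_nDv$. The Laplacian of $\rho_ng$ is $\rho_n^{-1}\Delta$. So $\lambda_n$ is a simple odd eigenvalue for this metric, with eigenfunction $D\varphi$.

We have $\rho_n=1$ outside $\supp(\rho-1)\cup\supp\beta_1$. This set is compact and lies above height $y_1/32$. Moreover $\rho_n-\rho\to0$ in $C^2$, so the curvature bound follows from (\ref{curv}). Finally, the normalized eigenfunction differs from $\pm u$ by $o(1)$ in $L^2$. By Proposition \ref{meas} a subsequence has the required limit. This completes the proof of Proposition \ref{main}, and hence of Theorems \ref{A} and \ref{B}. \qed

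\begin{thebibliography}{99}
\bibitem{An} N. Anantharaman, Entropy and the localization of eigenfunctions. Ann. of Math. 168 (2008), 435--475.
\bibitem{BZ} Y. Bonthonneau and S. Zelditch, Quantum ergodicity for Eisenstein functions. arXiv:1512.06802.
\bibitem{Br} S. Brooks, Logarithmic-scale quasimodes that do not equidistribute. arXiv:1303.2484.
\bibitem{BO} U. Bunke and M. Olbrich, On quantum ergodicity for vector bundles. arXiv:math/0411558.
\bibitem{CLT} A. Cohen, Z. Li and Z. Tao, Escape of mass for finite-area hyperbolic surfaces. arXiv:2610.37573.
\bibitem{CS} Y. Coud\`ene and B. Schapira, Generic measures for hyperbolic flows on non-compact spaces. arXiv:0707.2515.
\bibitem{DJ1} S. Dyatlov and L. Jin, Resonances for open quantum maps and a fractal uncertainty principle. arXiv:1608.02238.
\bibitem{DJ2} S. Dyatlov and L. Jin, Semiclassical measures on hyperbolic surfaces have full support. Acta Math. 220 (2018), 297--339.
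\bibitem{DJN} S. Dyatlov, L. Jin and S. Nonnenmacher, Control of eigenfunctions on surfaces of variable curvature. J. Amer. Math. Soc. 35 (2022), 361--465.
\bibitem{EN} S. Eswarathasan and S. Nonnenmacher, Strong scarring of logarithmic quasimodes. arXiv:1507.08371.
\bibitem{ES} S. Eswarathasan and L. Silberman, Scarring of quasimodes on hyperbolic manifolds. arXiv:1609.04912.
\bibitem{FND} F. Faure, S. Nonnenmacher and S. De Bi\`evre, Scarred eigenstates for quantum cat maps of minimal periods. Comm. Math. Phys. 239 (2003), 449--492.
\bibitem{GKP} D. Gottesman, A. Kitaev and J. Preskill, Encoding a qubit in an oscillator. Phys. Rev. A 64 (2001), 012310.
\bibitem{Ha} A. Hassell, Ergodic billiards that are not quantum unique ergodic. With an appendix by A. Hassell and L. Hillairet. Ann. of Math. 171 (2010), 605--618.
\bibitem{Ka} A. Kangabire, Bounds on the fractal uncertainty exponent and a spectral gap. arXiv:2406.06815.
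\bibitem{Li} E. Lindenstrauss, Invariant measures and arithmetic quantum unique ergodicity. Ann. of Math. 163 (2006), 165--219.
\bibitem{Ma} J. Marklof, Quantum leaks. arXiv:math-ph/0503066.
\bibitem{No} S. Nonnenmacher, Quantum ergodicity and semiclassical measures: mathematical results. arXiv:2606.12098.
\bibitem{Ra} J. Ralston, On the construction of quasimodes associated with stable periodic orbits. Comm. Math. Phys. 51 (1976), 219--242.
\bibitem{RS} Z. Rudnick and P. Sarnak, The behaviour of eigenstates of arithmetic hyperbolic manifolds. Comm. Math. Phys. 161 (1994), 195--213.
\bibitem{So} K. Soundararajan, Quantum unique ergodicity for $SL_2(\Z)\backslash\mathbb H$. Ann. of Math. 172 (2010), 1529--1538.
\bibitem{Ze} S. Zelditch, Mean Lindel\"of hypothesis and equidistribution of cusp forms and Eisenstein series. J. Funct. Anal. 97 (1991), 1--49.
\end{thebibliography}

\end{document}
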